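\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Op}{Op}

\begin{document}

\title[Compressible MHD below the classical threshold]{Local well-posedness for compressible ideal magnetohydrodynamics below the classical threshold}
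\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Compressible magnetohydrodynamics, Strichartz estimates, rough solutions, multiple characteristics, null structure}
\subjclass[2020]{Primary: 35L45, 35B65, Secondary: 35Q35, 76W05.}

\begin{abstract}
We show that the compressible ideal MHD equations in three dimensions are locally well-posed in $H^s$ for $s\geq \frac52-\frac1{13}$, provided that the magnetic field does not vanish and the Alfv\'en speed differs from the sound speed. The data may be large, and no additional regularity is required of vorticity, current, or entropy. The magnetosonic part of the system is conjugated to half-wave equations and satisfies Strichartz estimates. Alfv\'en and entropy waves do not disperse, and the solutions need not be Lipschitz. These waves are handled by a null structure and by energy estimates in thin tubes.
\end{abstract}

\maketitle

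\section{Introduction}

A compressible, inviscid, and perfectly conducting fluid in $\R^3$ is described by its \emph{pressure} $p$, \emph{velocity} $v$, \emph{magnetic field} $B$, and \emph{entropy} $\eta$. With $D_t=\partial_t+v\cdot\nabla$, the equations of ideal magnetohydrodynamics (MHD) read
\begin{equation}\label{eq:MHD}
\left\{
\begin{aligned}
&D_tp+\rho c^2\dv v=0,\\
&D_tv+\rho^{-1}\big(\nabla(p+\tfrac12|B|^2)-B\cdot\nabla B\big)=0,\\
&D_tB+B\dv v-B\cdot\nabla v=0,\qquad \dv B=0,\\
&D_t\eta=0.
\end{aligned}\right.
\end{equation}
The \emph{density} $\rho=\rho(p,\eta)>0$ is a smooth function on an open subset of $\R^2$ with $\partial_p\rho>0$. This includes the isentropic case. The \emph{sound speed} and the \emph{Alfv\'en speed} are
\[
c=(\partial_p\rho)^{-\frac12},\qquad a=\rho^{-\frac12}|B|.
\]
We write $U=(p,v,B,\eta)$ and consider states in the open set
\[
\OO=\{U:\ B\neq0,\ a\neq c\}\subset\R^8.
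\]
For a polytropic gas with adiabatic exponent $\gamma$, the condition is $0<|B|^2\neq\gamma p$.

The evolution equations form a symmetrizable hyperbolic system
\[
\partial_tU+A^j(U)\partial_jU=0,
\]
with summation over $j=1,2,3$. Hence they are locally well-posed in $H^s$ for $s>\frac52$ (Kato \cite{Kato}, Majda \cite{Majda}). The purpose of this paper is to lower this threshold. To our knowledge, no well-posedness result for \eqref{eq:MHD} in $H^s(\R^3)$ with $s\le\frac52$ was known. In the opposite direction, An--Chen--Yin \cite{AnChenYin} proved ill-posedness in $H^2$.

For quasilinear wave equations, the classical threshold was lowered by Bahouri--Chemin \cite{BahouriChemin} and Tataru \cite{Tataru}, and the sharp result in three dimensions is due to Smith--Tataru \cite{SmithTataru}. In these works Strichartz estimates bound the gradient of the solution in $L^1_tL^\infty_x$. For the compressible Euler equations this succeeds if the vorticity has additional regularity; see Disconzi--Luo--Mazzone--Speck \cite{DLMS}, Wang \cite{Wang}, and Andersson--Zhang \cite{AnderssonZhang}. Rough vorticity causes ill-posedness of the incompressible Euler equations in $H^{5/2}$ (Bourgain--Li \cite{BourgainLi}). For a class of elastic materials in which the slower waves decouple and are more regular, see An--Chen--Yu \cite{AnChenYu}.

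The closest results concern \emph{incompressible} MHD with a \emph{constant} nonzero initial magnetic field. In Lagrangian coordinates, Alfv\'en waves then solve a one-dimensional wave equation with constant coefficients. Zhang \cite{Zhang} found a null structure in this formulation and solved the Lagrangian problem for initial velocities in $H^s(\R^3)$, $s>2$. Giardi \cite{Giardi} proved existence and uniqueness for the Eulerian problem in the same range. In \eqref{eq:MHD} the Alfv\'en waves are coupled to slow and fast magnetosonic waves. The speeds depend on the solution, and the characteristic sheets cross and touch.

Our starting point is the work of Schippa \cite{Schippa} on Maxwell equations in partially anisotropic media; see also \cite{SchippaSchnaubelt}. There the system is diagonalized in phase space. The non-degenerate components solve half-wave equations, and the degenerate ones are controlled by the divergence conditions. Two sheets touch along an axis, which requires a careful normalization of the conjugating symbols. The same geometry occurs in \eqref{eq:MHD}, with the axis given by $B$. We use $\dv B=0$ to split off a $4\times4$ system for the magnetosonic waves, and we conjugate it to four half-wave equations.

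To state the results, fix a compact set $K\subset\OO$, a constant state $\bar U\in K$, and $M>0$. We consider solutions to \eqref{eq:MHD} on $[0,T]\times\R^3$ with
\begin{equation}\label{eq:Standing}
0<T\le1,\qquad U(t,x)\in K,\qquad \|U-\bar U\|_{L^\infty([0,T];H^{s_0})}\le M,
\end{equation}
where
\[
s_0=\frac52-\frac1{13}.
\]

\begin{theorem}[Strichartz estimates for the magnetosonic part]\label{thm:Strichartz}
Every solution to \eqref{eq:MHD} which satisfies \eqref{eq:Standing} obeys
\[
\big\|\big(\nabla p,\ \nabla|B|,\ \dv v\big)\big\|_{L^2([0,T];L^\infty(\R^3))}\le C(K,M).
\]
\end{theorem}

There is no such bound for $\nabla U$. For instance, constant $p$ and $B$, $v=0$, and an arbitrary $\eta=\eta(x)$ give a stationary solution. Thus the usual combination of Strichartz and energy estimates does not apply. Our main result is that well-posedness holds nevertheless.

\begin{theorem}[Local well-posedness]\label{thm:LWP}
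Let $s_0\le s\le\frac52$, let $K_0\subset\OO$ be compact, $\bar U\in K_0$, and $M_0>0$. There is $T=T(K_0,M_0)>0$ with the following properties. Consider data $U_0\in\bar U+H^s(\R^3)$ with values in $K_0$, $\dv B_0=0$, and $\|U_0-\bar U\|_{H^{s_0}}\le M_0$.
\begin{itemize}
\item[(i)] There is a solution $U\in\bar U+C([0,T];H^s)$ to \eqref{eq:MHD} with $U(0)=U_0$ and values in a compact subset of $\OO$.
\item[(ii)] It is unique among the solutions in $\bar U+L^\infty([0,T];H^{s_0})$ with values in a compact subset of $\OO$.
\item[(iii)] On this set of data, the map $U_0\mapsto U$ is continuous from $H^s$ to $C([0,T];H^s)$ and Lipschitz continuous from $L^2$ to $C([0,T];L^2)$.
\item[(iv)] If $U_0\in\bar U+H^{s'}$ with $s'>\frac52$, then $U\in\bar U+C([0,T];H^{s'})$.
\end{itemize}
\end{theorem}

We do not claim that $s_0$ is optimal. The range $2<s<s_0$ is not treated here, and neither are data for which $B=0$ or $a=c$ somewhere.

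The new difficulty compared to \cite{Schippa} is that the three non-dispersive components, two Alfv\'en waves and the entropy wave, are not controlled by a constraint. They can stay concentrated in thin space-time tubes. However, two such waves of the same family interact only through a gradient, the magnetic pressure. In the incompressible case this is the structure behind \cite{BardosSulemSulem,Zhang,Giardi}. We show that all \emph{other} components of a wave of higher frequency carry little energy in such a tube. The errors in this estimate involve the unbounded function $\nabla U$. They have the same null structure, so they are controlled by the tube estimate itself. On the axis, one magnetosonic sheet has the same group velocity as an Alfv\'en wave, and transversality fails. This is compensated by the vanishing of the conjugating symbol there (Lemma \ref{lem:Diagonalization}).

Several tools are borrowed. Working on short, frequency-dependent time intervals goes back to \cite{BahouriChemin,Tataru}. Our bounded monotone weights are in the spirit of local smoothing estimates and of Alinhac's ghost weight \cite{Alinhac}. The crossings of the MHD eigenvalues were analyzed by M\'etivier--Zumbrun \cite{MetivierZumbrun} and Kwon \cite{Kwon}; we derive the facts that we need directly.

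\medskip

\emph{Outline of the paper.} Section \ref{sec:Preliminaries} contains the null structure and pointwise bounds by maximal functions. In Section \ref{sec:Strichartz} we diagonalize the symbol and prove Theorem \ref{thm:Strichartz} together with bilinear estimates. Section \ref{sec:Energy} contains the energy estimates, both global and in tubes, at a single frequency. Theorem \ref{thm:LWP} is proved in Section \ref{sec:LWP}.

\section{Preliminaries}\label{sec:Preliminaries}

\subsection{Notation and standing assumptions}
Up to Section \ref{subsec:Conclusion}, $U=\bar U+u$ is a solution satisfying \eqref{eq:Standing}. Constants may depend on $K$ and $M$, but not on $T$. Constants denoted by $C_K$ depend only on $K$. Smooth functions of the state are cut off outside a neighbourhood of $K$, so that they belong to $C_c^\infty(\R^8)$. We set
\[
\eps=\tfrac1{13},\qquad \delta=\tfrac2{25},\qquad\text{so that}\quad s_0=\tfrac52-\eps,\quad \eps<\delta .
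\]
We write $\|\cdot\|_q$ for the norm of $L^q(\R^3)$, $L^rL^q=L^r([0,T];L^q(\R^3))$, and $\la x\ra=1+|x|$. The components of $w\in\R^8$ are $(w^p,w^v,w^B,w^\eta)$. The time variable is often suppressed.

The letters $\lambda,\mu,\nu$ denote elements of $2^{\N_0}$. Let $\phi$ be smooth and radial with $\phi=1$ for $|\xi|\le1$ and $\phi=0$ for $|\xi|\ge2$. Put $S_{\le\lambda}=\phi(D/\lambda)$, $S_{\le r}=0$ for $r<1$, $S_\lambda=S_{\le\lambda}-S_{\le\lambda/2}$, and $f_\lambda=S_\lambda f$. These operators act in $x$ only. We also fix a real radial $\psi\in C_c^\infty(\R^3\setminus0)$ which equals $1$ near $\{\frac12\le|\xi|\le2\}$.

Sobolev embedding, Bernstein's inequality, and the equation give, uniformly in time,
\begin{equation}\label{eq:Basic}
\|\partial_{t,x}U\|_{L^2\cap L^{3/\eps}}\lesssim1,\qquad
\|\partial_{t,x}S_{\le\lambda}u\|_\infty\lesssim\lambda^\eps,\qquad
\|u-S_{\le\lambda}u\|_\infty\lesssim\lambda^{\eps-1}.
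\end{equation}
Hence $U$ is H\"older continuous in $(t,x)$ with exponent $1-\eps$. For smooth $F$ we have
\begin{equation}\label{eq:Commutator}
\|S_\lambda(fg)\|_2\lesssim\lambda^\eps\|f\|_2\|g\|_{3/\eps},\qquad
\|[S_\lambda,F(U)]\nabla f\|_2\lesssim\lambda^\eps\|f\|_2 .
\end{equation}
The first bound is Bernstein's inequality. For the second, integrate by parts in the kernel representation and use the first bound and H\"older continuity.

\begin{definition}
Let $P=\partial_t+A^j(U)\partial_j$. A \emph{wave of frequency $\lambda$} is a function $w:[0,T]\times\R^3\to\R^8$ with $\dv w^B=0$, with spatial Fourier support in $\{\lambda/2\le|\xi|\le2\lambda\}$ (in $\{|\xi|\le2\}$ if $\lambda=1$), and with
\[
\|w\|_{Y_\lambda}=\|w\|_{L^\infty L^2}+\lambda^{-\frac12}\|Pw\|_{L^\infty L^2}<\infty.
\]
\end{definition}

The functions $u_\lambda$ are waves, and
\begin{equation}\label{eq:YBound}
\|Pu_\lambda\|_{L^\infty L^2}\lesssim\lambda^{\eps-s_0},\qquad \|u_\lambda\|_{Y_\lambda}\lesssim\lambda^{-s_0}.
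\end{equation}
Indeed,
\[
Pu_\lambda=[A^j(U),S_\lambda]\partial_j(u-S_{\le\lambda/16}u)-S_\lambda\big(A^j(U)\partial_jS_{\le\lambda/16}u\big).
\]
The first term is bounded by \eqref{eq:Commutator}. The second is present only for $\lambda\ge16$. In it we may replace $A^j(U)$ by $(1-S_{\le\lambda/16})A^j(U)$, which is $O(\lambda^{-s_0})$ in $L^2$ by Moser's estimate, and then use \eqref{eq:Basic}.

\subsection{Polarizations and the null structure}
The symbol $A(U,\xi)=\xi_jA^j(U)$ is given by
\begin{equation}\label{eq:Symbol}
(A(U,\xi)-v\cdot\xi)w=
\begin{pmatrix}
\rho c^2\,\xi\cdot w^v\\
\rho^{-1}\big((w^p+B\cdot w^B)\xi-(B\cdot\xi)w^B\big)\\
(\xi\cdot w^v)B-(B\cdot\xi)w^v\\
0
\end{pmatrix}.
\end{equation}
It is symmetric for the \emph{energy inner product}, whose quadratic form is
\[
(\rho c^2)^{-1}|w^p|^2+\rho|w^v|^2+|w^B|^2+|w^\eta|^2.
\]
Let $b=B/|B|$. For $\xi\in\R^3$ write $\xi_\parallel=b\cdot\xi$ and $\xi_\perp=\xi-\xi_\parallel b$. We split $\R^8$ into the subspaces
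\begin{gather*}
E_\pm=\{(0,z,\mp\sqrt\rho\,z,0):z\perp b\},\qquad E_0=\{(0,0,0,\ast)\},\\
E_\parallel=\{w: w^v_\perp=w^B_\perp=0,\ w^\eta=0\}.
\end{gather*}
The corresponding projections $e_\alpha=e_\alpha(U)$ are smooth on $\OO$. The Alfv\'en and entropy waves take values in $E_\pm$ and $E_0$, and their velocities are
\[
V_\pm=v\pm ab,\qquad V_0=v.
\]
Let $\I$ be the set of all pairs $(\alpha,\beta)\in\{+,-,0,\parallel\}^2$ except $(+,+)$, $(-,-)$, and $(0,0)$. For $z\in\R^3$ put $\iota z=(0,\rho^{-1}z,0,0)$. We denote by $dA^j(U)[r]$ the derivative of $A^j$ in the direction $r\in\R^8$, and we define the bilinear expression $n_U$ by
\begin{equation}\label{eq:NullSplit}
dA^j(U)[r]\,\partial_jf=n_U(r,\nabla f)+\iota\,(r^B\cdot\partial_jf^B)_{j=1,2,3}.
\end{equation}

\begin{lemma}\label{lem:Null}
Let $U\in K$ be a state, and let $f:\R^3\to\R^8$ satisfy $\dv f^B=0$. Then
\begin{align}
|\dv f^v|&\lesssim|(1-e_\alpha)\nabla f|\quad\text{for each }\alpha\in\{+,-,0\},\label{eq:DivNull}\\
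|n_U(r,\nabla f)|&\lesssim\sum_{(\alpha,\beta)\in\I}|e_\alpha r|\,|e_\beta\nabla f|.\label{eq:Null}
\end{align}
\end{lemma}

\begin{proof}
The map $w\mapsto w^v$ vanishes on $E_0$, and $w\mapsto w^v\pm\rho^{-1/2}w^B$ vanishes on $E_\pm$. Since $\dv f^B=0$, this gives \eqref{eq:DivNull}.

If $r,w\in E_0$, then $dA(U,\xi)[r]w=0$. If $r,w$ both lie in $E_+$ or both lie in $E_-$, then $\rho$ and $c$ do not vary in the direction $r$, and
\[
(r^v\cdot\xi)w^v=\rho^{-1}(r^B\cdot\xi)w^B,\qquad (r^v\cdot\xi)w^B=(r^B\cdot\xi)w^v.
\]
Differentiating \eqref{eq:Symbol}, we find in this case
\[
dA(U,\xi)[r]w=\big(0,\ \rho^{-1}(r^B\cdot w^B)\xi,\ (\xi\cdot w^v)r^B,\ 0\big).
\]
Thus the bilinear expression $n_U(r,\nabla f)-(0,0,r^B\dv f^v,0)$ vanishes whenever $r$ and all $\partial_jf$ belong to the same $E_\alpha$, $\alpha\in\{+,-,0\}$. It is therefore bounded by the right-hand side of \eqref{eq:Null}. So is $r^B\dv f^v$, by \eqref{eq:DivNull}.
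\end{proof}

\subsection{Maximal functions}
We use Peetre's maximal function \cite{Peetre} at scale $\lambda$,
\[
f^*(x)=\sup_y\la\lambda(x-y)\ra^{-4}|f(y)|.
\]
The scale is always the frequency of the wave under consideration. The function $f^*$ is \emph{slowly varying}, that is, $f^*(x)\le\la\lambda(x-y)\ra^4f^*(y)$. If $\hat f$ is supported in $\{|\xi|\lesssim\lambda\}$, a reproducing formula and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:Peetre}
\sup_y\la\lambda(x-y)\ra^{-6}|f(y)|^2\lesssim\int\lambda^3\la\lambda h\ra^{-6}|f(x+h)|^2\,dh .
\end{equation}
In particular $\|f^*\|_2\lesssim\|f\|_2$. For a wave $w$ of frequency $\lambda$ and $\alpha\in\{+,-,0,\parallel\}$ we set
\[
\M_\alpha w=\big(|e_\alpha(U)w|+\lambda^{\eps-1}|w|\big)^*.
\]
The missing Lipschitz bound for $U$ is replaced by the functions
\[
\Omega_\alpha=\sum_\mu\mu\,\M_\alpha u_\mu,\qquad \Omega=\sum_\alpha\Omega_\alpha\in L^\infty L^2.
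\]
They serve as pointwise gradients in the sense of Haj\l asz \cite{Hajlasz}.

\begin{lemma}\label{lem:Maximal}
Let $w$ be a wave of frequency $\lambda$, and let $m\in C_c^\infty(\R^3)$ be scalar. Then
\begin{equation}\label{eq:Maximal}
\big|e_\alpha(U(x))\,(m(D/\lambda)w)(y)\big|\lesssim\la\lambda(x-y)\ra^5\min\{\M_\alpha w(x),\M_\alpha w(y)\}.
\end{equation}
Moreover, $|e_\alpha(U)\nabla U|\lesssim\Omega_\alpha$, $|\partial_tU|\lesssim\Omega$, and
\begin{equation}\label{eq:Hajlasz}
\big|e_\alpha(U(x))(U(y)-U(x))\big|\lesssim|x-y|\,(\Omega_\alpha(x)+\Omega_\alpha(y)).
\end{equation}
\end{lemma}

\begin{proof}
Since $|U(x)-U(z)|\lesssim\lambda^{\eps-1}\la\lambda(x-z)\ra$, we have
\[
|e_\alpha(U(x))w(z)|\lesssim\la\lambda(x-z)\ra\,\M_\alpha w(z).
\]
Integrate against the kernel of $m(D/\lambda)$ and use that $\M_\alpha w$ is slowly varying. This gives \eqref{eq:Maximal}, which applies in particular to $w$ and $\lambda^{-1}\nabla w$. The bound for $\nabla U$ follows by summation, and the bound for $\partial_tU$ follows from the equation.

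For \eqref{eq:Hajlasz} we treat each $u_\mu$ separately. If $\mu|x-y|\le1$, integrate \eqref{eq:Maximal} for $\nabla u_\mu$ along the segment from $x$ to $y$. If $\mu|x-y|>1$, use the last display with $z=x$ and $z=y$.
\end{proof}

\subsection{Pseudo-differential operators with rough symbols}
Fix $\lambda$. For matrix-valued $m\in C_c^\infty(\R^8\times\R^3)$ let $\Op(m)=m(U(t,x),D/\lambda)$. Its kernel is $k_m(U(x),x-y)$, where $k_m$ and $\partial_Uk_m$ are $O(\lambda^3\la\lambda(x-y)\ra^{-n})$ for every $n$. Hence $(\Op(m)f)^*\lesssim f^*$, and the same holds for the adjoint $\Op(m)^\dagger$. We call an operator $\mathsf R$ a \emph{remainder} if
\[
|\la\mathsf Rf,g\ra_{L^2}|\lesssim\int\Omega\,f^*g^*\,dx .
\]
This property is preserved under composition, on either side, with bounded functions and with operators $\Op(m)$.

\begin{lemma}\label{lem:Calculus}
The operators
\[
\lambda\big(\Op(m)\Op(m')-\Op(mm')\big),\quad \lambda\big(\Op(m)^\dagger-\Op(m^\dagger)\big),\quad [\partial_t,\Op(m)]
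\]
are remainders.
\end{lemma}

\begin{proof}
The first operator maps $f$ to
\[
\lambda\iint k_m(U(x),x-y)\big(k_{m'}(U(y),y-z)-k_{m'}(U(x),y-z)\big)f(z)\,dz\,dy .
\]
The second has the kernel $\lambda(k_{m^\dagger}(U(y),x-y)-k_{m^\dagger}(U(x),x-y))$. By \eqref{eq:Hajlasz}, both images of $f$ are bounded at $x$ by a multiple of
\[
\int\lambda^3\la\lambda(x-y)\ra^{-10}(\Omega(x)+\Omega(y))f^*(y)\,dy .
\]
Now pair with $g$ and use that $f^*$ and $g^*$ are slowly varying. For the third operator use $|\partial_tU|\lesssim\Omega$.
\end{proof}

\section{Strichartz and bilinear estimates}\label{sec:Strichartz}

\subsection{Diagonalizing the principal symbol}\label{subsec:Diagonalization}
In this subsection $U\in\OO$ is a state and $\xi\ne0$. Let $\PP(\xi)$ be the projection which removes from $w^B$ its component along $\xi$. Since $(0,0,\xi,0)$ is an eigenvector of $A(U,\xi)$, symmetry shows that $\PP$ commutes with $A$. Define
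\[
\mathcal C(U,\xi)w=\Big(\frac{w^p}{c\sqrt\rho},\ w^B_\parallel,\ \sqrt\rho\,w^v_\parallel,\ \sqrt\rho\,\frac{\xi_\perp\cdot w^v}{|\xi|}\Big)\in\C^4 .
\]
On the range of $\PP$ we have $\xi_\perp\cdot w^B=-\xi_\parallel w^B_\parallel$. With this, \eqref{eq:Symbol} gives $\mathcal C\PP(A-v\cdot\xi)=H\mathcal C\PP$, where
\[
H=\begin{pmatrix}0&H_1\\H_2&0\end{pmatrix},\quad
H_1=\begin{pmatrix}c\xi_\parallel&c|\xi|\\0&a|\xi|\end{pmatrix},\quad
H_2=\begin{pmatrix}c\xi_\parallel&0\\c|\xi_\perp|^2/|\xi|&a|\xi|\end{pmatrix}.
\]
The matrix $H_1H_2$ has trace $(a^2+c^2)|\xi|^2$ and determinant $a^2c^2\xi_\parallel^2|\xi|^2$. Hence the eigenvalues of $H$ solve
\begin{equation}\label{eq:Dispersion}
\tau^4-(a^2+c^2)|\xi|^2\tau^2+a^2c^2\xi_\parallel^2|\xi|^2=0.
\end{equation}
They are $\tau_{1,2}=\pm\tau_f$ (fast waves) and $\tau_{3,4}=\pm\tau_s$ (slow waves), where
\begin{gather*}
\tau_f=\Big(\frac{(a^2+c^2)|\xi|^2+\Delta}2\Big)^{\frac12},\qquad \tau_s=\frac{ac\,\xi_\parallel|\xi|}{\tau_f},\\
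\Delta=\tau_f^2-\tau_s^2=|\xi|\big((a^2-c^2)^2|\xi|^2+4a^2c^2|\xi_\perp|^2\big)^{\frac12}.
\end{gather*}
Because $a\ne c$, we have $\Delta>0$, and these functions are smooth on $\OO\times(\R^3\setminus0)$. So are the projections $\Pi_f=(H^2-\tau_s^2)/\Delta$ and $\Pi_s=1-\Pi_f$, which have rank two. Put
\[
\Pi_{1,2}=\tfrac12(\Pi_f\pm H\Pi_f/\tau_f),\qquad \Pi_{3,4}=\tfrac12(\Pi_s\pm H\Pi_s/\tau_s).
\]
If $\xi_\parallel=0$, then $H$ has rank two, so its kernel is the range of $\Pi_s$. Thus $H\Pi_s$ is divisible by $\xi_\parallel$, and all $\Pi_j$ are smooth. They satisfy $\sum_j\Pi_j=1$ and $\Pi_jH=\tau_j\Pi_j$. With
\[
\omega_j=v\cdot\xi+\tau_j,\qquad m_j=\Pi_j\,\mathcal C\,\PP,
\]
we obtain smooth symbols, homogeneous in $\xi$ of degree one and zero, such that
\begin{equation}\label{eq:Diagonal}
m_jA=\omega_jm_j,\qquad \sum_{j=1}^4m_j=\mathcal C\PP .
\end{equation}

\begin{lemma}\label{lem:Diagonalization}
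Let $j\in\{1,\dots,4\}$.
\begin{itemize}
\item[(i)] At every $(U,\xi)$, some directional $\xi$-derivative of $\omega_j$ of order two or three is nonzero.
\item[(ii)] For $\alpha\in\{+,-,0\}$ there are smooth matrix symbols $m_{jk}$ on $\OO\times(\R^3\setminus0)$, homogeneous of degree zero, with
\[
m_j=\sum_{k=1}^3(\partial_{\xi_k}\omega_j-V_\alpha^k)\,m_{jk}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Differentiating \eqref{eq:Dispersion} perpendicularly to $b$ gives
\begin{equation}\label{eq:GroupVelocity}
(\nabla_\xi\tau_j)_\perp=\pm\frac{\tau_j^3}{|\xi|^2\Delta}\,\xi_\perp ,
\end{equation}
with the plus sign for fast waves. If $\tau_j\neq0$, take a unit vector orthogonal to $b$ and $\xi$. By \eqref{eq:GroupVelocity}, the second derivative of $\tau_j$ in this direction is $\pm\tau_j^3/(|\xi|^2\Delta)\ne0$. If $\tau_j=0$, then $\tau_j=\pm\tau_s$ and $\xi_\parallel=0$. Near such a point, $\tau_f^2=(a^2+c^2)|\xi|^2-\tau_s^2$ implies
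\begin{equation}\label{eq:Cusp}
\tau_s=c_0\xi_\parallel+\frac{c_0^3\,\xi_\parallel^3}{2(a^2+c^2)|\xi_\perp|^2}+O(|\xi_\parallel|^5),\qquad c_0=\frac{ac}{\sqrt{a^2+c^2}}\in(0,a).
\end{equation}
This proves (i).

For (ii) let $\Gamma=\nabla_\xi\omega_j-V_\alpha$, and note that $\Gamma_\perp=(\nabla_\xi\tau_j)_\perp$. It suffices to construct $m_{jk}$ locally; we then use a partition of unity and extend homogeneously from $|\xi|=1$. Where $\Gamma\neq0$, take $m_{jk}=\Gamma_km_j/|\Gamma|^2$.

Consider a point with $\Gamma=0$. There $\tau_j\ne0$ by \eqref{eq:Cusp}, since $c_0\notin\{0,a\}$. Hence $\xi_\perp=0$ by \eqref{eq:GroupVelocity}. Euler's identity gives $\tau_j=(V_\alpha-v)\cdot\xi$, and so $\tau_j^2=a^2|\xi|^2$. On the axis $\{\xi_\perp=0\}$ the only possible values of $\tau_j^2$ are $a^2|\xi|^2$ and $c^2|\xi|^2$. Therefore $\tau_j^2=a^2|\xi|^2$ at all nearby points $(U,\xi)$ of the axis.

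On the axis, the second and fourth components of $\mathcal C\PP w$ vanish, and $H^2=c^2|\xi|^2$ on such vectors. Since $a\ne c$, it follows that $m_j=0$ at these nearby points. By Taylor's formula, $m_j$ is locally a combination of the components of $\xi_\perp$ with smooth coefficients. By \eqref{eq:GroupVelocity}, $\xi_\perp$ is locally a smooth multiple of $\Gamma_\perp$.
\end{proof}

We also need the remaining eigenvectors. For $\xi_\perp\neq0$, the kernel of $\mathcal C$ in the range of $\PP$ is spanned by
\[
(0,\ b\times\xi,\ \mp\sqrt\rho\,b\times\xi,\ 0)\in E_\pm,\qquad (0,0,0,1)\in E_0 .
\]
These are eigenvectors of $A$ with eigenvalues $V_\alpha\cdot\xi$, and they satisfy $\xi\cdot w^v=0$. Their orthogonal complement in the range of $\PP$ is invariant, and there $\mathcal C$ conjugates $A$ to $v\cdot\xi+H$. Hence, for almost every $\xi$, the range of $\PP$ is the sum of seven eigenlines which are orthogonal for the energy inner product: these three, and four with eigenvalues $\omega_j$. The associated projections need not be smooth. We use them only as bounded Fourier multipliers on $L^2$, for a constant state.

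\subsection{Reduction to constant coefficients}
To a dyadic scale $\mu$ we attach
\begin{equation}\label{eq:Scales}
\ell=\mu^{-\frac{13}{25}},\qquad L=\mu\ell,\qquad\text{so that}\quad \ell^{1-\eps}=L^{-1},\quad L^{-\frac16}=\mu^{-\delta}.
\end{equation}
We partition $[0,T]$ into $O(\ell^{-1})$ intervals $I=[t_I,t_I+\ell)\cap[0,T]$, and $\R^3$ into lattice cubes $Q$ of side $\ell$ with centres $x_Q$. For a \emph{cell} $I\times Q$ put $U_Q=U(t_I,x_Q)$. H\"older continuity gives
\begin{equation}\label{eq:Freeze}
|U(t,x)-U_Q|\lesssim L^{-1}\la(x-x_Q)/\ell\ra\qquad(t\in I,\ x\in\R^3).
\end{equation}
For $\alpha\in\{+,-,0\}$, an \emph{$\alpha$-tube} of scale $\mu$ is a nonempty set
\[
\T=\{(t,x)\in I\times Q:\ x-(t-t_I)V_\alpha(U_Q)\in Q'\},
\]
where $Q'$ is a lattice cube of side $\mu^{-1}$. For each $\alpha$, these tubes partition the cells. Since $a\gtrsim1$, an $\alpha$-tube and a $\beta$-tube with $\alpha\ne\beta$ meet in a set of measure $O(\mu^{-4})$.

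\begin{lemma}\label{lem:Structure}
Let $w$ be a wave of frequency $\nu\le\mu$ with $\|w\|_{Y_\nu}\le1$, and let $I$ be an interval of scale $\mu$. There are a function $\gamma\geq 0$ on $I$ and numbers $c_\T\ge0$, indexed by the tubes of scale $\mu$ in $I\times\R^3$, such that
\[
\|\gamma\|_{L^2(I)}\lesssim\ell^{\frac12}\mu^{\frac32-\delta},\qquad \sum_\T c_\T^2\lesssim\mu^3,
\]
and such that on $I\times\R^3$, for $\alpha\in\{+,-,0\}$,
\[
\M_\parallel w+\nu^{-1}|\dv w^v|\le\gamma(t),\qquad
\M_\alpha w\le\gamma(t)+\sum_{\alpha\text{-tubes }\T}c_\T1_\T .
\]
\end{lemma}

\begin{proof}
Terms of size $O(\mu^{3/2}L^{-1})=O(\mu^{1/2}\ell^{-1})$ can be included in $\gamma$, and we call them negligible. Since $|w|\lesssim\nu^{3/2}$, this disposes of the case $\nu=1$. Let $\nu\ge2$.

\emph{Localization.} Let $\chi_Q$ be a cutoff at scale $\ell$ which equals $1$ on the $\ell$-neighbourhood of $Q$. Put
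\[
w_Q=\psi(D/\nu)\PP(D)(\chi_Qw).
\]
The multiplier $\psi(D/\nu)\PP(D)$ fixes $w$. Its commutator with $\chi_Q$ has norm $O((\nu\ell)^{-1})$ on $L^\infty$, and the same holds for $\nu^{-1}\nabla\psi(D/\nu)$. Hence $w_Q-\chi_Qw$ and $\nu^{-1}(\dv w_Q^v-\chi_Q\dv w^v)$ are negligible. In the supremum defining $\M_\alpha w(x)$, the term $\nu^{\eps-1}|w|$ and the points $y$ with $|x-y|>\ell$ are negligible as well. By \eqref{eq:Freeze} we obtain on $I\times Q$, for all four $\alpha$ and up to negligible terms,
\begin{equation}\label{eq:Localized}
\M_\alpha w\le\big(e_\alpha(U_Q)w_Q\big)^*,\qquad \nu^{-1}|\dv w^v|\le\nu^{-1}|\dv w_Q^v| .
\end{equation}

The operator $P_Q=\partial_t+A^j(U_Q)\partial_j$ commutes with $\psi(D/\nu)\PP(D)$. By \eqref{eq:Freeze} and the bounded overlap of the cutoffs, for $t\in I$,
\[
\Big(\sum_Q\|P_Qw_Q\|_2^2\Big)^{\frac12}\lesssim\|Pw\|_2+(L^{-1}\nu+\ell^{-1})\|w\|_2\lesssim\ell^{-1}.
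\]
Therefore $d_Q=\|w_Q(t_I)\|_2+\|P_Qw_Q\|_{L^1(I;L^2)}$ satisfies $\sum_Qd_Q^2\lesssim1$. Using the seven eigenlines of $A(U_Q,\xi)$, we write
\[
w_Q=w_{Q,+}+w_{Q,-}+w_{Q,0}+\sum_{j=1}^4w_{Q,j}.
\]

\emph{The magnetosonic parts.} The function $w_{Q,j}$ solves a half-wave equation with symbol $\omega_j(U_Q,\xi)$. Its data in $L^2$ and its source in $L^1(I;L^2)$ are $O(d_Q)$. Lemma \ref{lem:Diagonalization}(i), a partition of unity, and van der Corput's lemma \cite[Chapter VIII]{Stein} give
\[
\Big|\int e^{i(x\cdot\xi-t\omega_j(U_Q,\xi))}\tilde\psi(\xi/\nu)\,d\xi\Big|\lesssim\nu^3\la\nu t\ra^{-\frac13}
\]
for any fixed $\tilde\psi\in C_c^\infty(\R^3\setminus0)$. The constant is uniform because $K$ is compact. The $TT^*$ argument, Young's inequality in time, and Duhamel's formula yield
\[
\|w_{Q,j}\|^2_{L^2(I;L^\infty)}\lesssim\nu^{\frac83}\ell^{\frac23}d_Q^2\le\ell\mu^{3-2\delta}d_Q^2 .
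\]
So we may include a multiple of $(\sum_{Q,j}\|w_{Q,j}(t)\|_\infty^2)^{1/2}$ in $\gamma$. By Bernstein's inequality this also bounds $\nu^{-1}\dv w_{Q,j}^v$.

\emph{The transported parts.} For $\alpha\in\{+,-,0\}$, the function $w_{Q,\alpha}$ takes values in $E_\alpha(U_Q)$ and has $\dv w_{Q,\alpha}^v=0$. Hence it enters \eqref{eq:Localized} only in the bound for $\M_\alpha w$. With $V=V_\alpha(U_Q)$ it solves $(\partial_t+V\cdot\nabla)w_{Q,\alpha}=F$, where $\|F\|_{L^1(I;L^2)}\lesssim d_Q$. Thus $w_{Q,\alpha}^*(t,x)\le\Psi(x-(t-t_I)V)$ with
\[
\Psi(y)=w_{Q,\alpha}^*(t_I,y)+\int_IF^*(t',y+(t'-t_I)V)\,dt'.
\]
By \eqref{eq:Peetre}, $\|\Psi\|_2\lesssim d_Q$. Moreover, $\Psi$ is slowly varying at scale $\nu\le\mu$. For the tube defined by $Q'$ let $c_\T=\sup_{Q'}\Psi$. Then $c_\T^2\lesssim\mu^3\int_{Q'}\Psi^2$, and summation over $Q'$ and $Q$ finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Strichartz} and bilinear estimates}
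For a wave of frequency $\lambda$ we define
\[
\|w\|_{X_\lambda}=\|w\|_{Y_\lambda}+\sup\ \ell^{-\frac12}\mu^\delta\|\M_\beta w\|_{L^2(\T)}.
\]
The supremum is over $\mu\le\lambda$, $\alpha\in\{+,-,0\}$, all $\alpha$-tubes $\T$ of scale $\mu$, and $\beta\in\{+,-,0,\parallel\}\setminus\{\alpha\}$. This norm is finite, because \eqref{eq:Peetre} gives
\begin{equation}\label{eq:Trivial}
\|w\|_{X_\lambda}\lesssim\lambda^\delta\|w\|_{Y_\lambda}.
\end{equation}

\begin{proposition}\label{prop:Bilinear}
Let $f$ and $g$ be waves of frequencies $\mu\le\nu$, and let $(\alpha,\beta)\in\I$. Then
\begin{align}
\|\M_\parallel f\|_{L^2L^\infty}+\mu^{-1}\|\dv f^v\|_{L^2L^\infty}&\lesssim\mu^{\frac32-\delta}\|f\|_{Y_\mu},\label{eq:Str}\\
\|\M_\alpha f\,\M_\beta g\|_{L^2L^2}&\lesssim\mu^{\frac32-\delta}\|f\|_{Y_\mu}\|g\|_{X_\nu},\label{eq:BilX}\\
\|\M_\alpha f\,\M_\beta g\|_{L^2L^2}&\lesssim\nu^{\frac32-\delta}\|f\|_{Y_\mu}\|g\|_{Y_\nu}.\label{eq:BilY}
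\end{align}
\end{proposition}

\begin{proof}
Normalize the norms on the right to one. In each case we bound the square of the left-hand side on an interval $I$ and sum over the $O(\ell^{-1})$ intervals. Estimate \eqref{eq:Str} is immediate from Lemma \ref{lem:Structure}.

For \eqref{eq:BilX} apply the lemma to $f$ at scale $\mu$. This gives
\[
\|\M_\alpha f\,\M_\beta g\|^2_{L^2(I\times\R^3)}\lesssim\|\gamma\|_{L^2(I)}^2+\sum_{\alpha\text{-tubes}}c_\T^2\|\M_\beta g\|_{L^2(\T)}^2\lesssim\ell\mu^{3-2\delta}.
\]
Here the sum is absent if $\alpha$ is $\parallel$, and otherwise $\beta\ne\alpha$.

For \eqref{eq:BilY} apply the lemma to both waves at scale $\nu$. Marking the objects for $g$ with a prime, we have
\[
\M_\alpha f\,\M_\beta g\le\gamma\,\M_\beta g+\gamma'\,\M_\alpha f+\sum_{\T,\T'}c_\T c'_{\T'}1_{\T\cap\T'} .
\]
The sum runs over $\alpha$-tubes $\T$ and $\beta$-tubes $\T'$. It is present only if $\alpha,\beta\in\{+,-,0\}$, and then $\alpha\ne\beta$. Its squared $L^2$-norm is $O(\nu^3\nu^3\nu^{-4})$, and $\nu^2\le\nu^2L^{2/3}=\ell\nu^{3-2\delta}$. The first two terms are estimated as before.
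\end{proof}

\begin{corollary}\label{cor:Omega}
We have $\|\Omega_\parallel\|_{L^2L^\infty}+\|\dv v\|_{L^2L^\infty}\lesssim1$. For every wave $w$ of frequency $\lambda$,
\begin{equation}\label{eq:Key}
\sum_{(\alpha,\beta)\in\I}\|\Omega_\alpha\,\M_\beta w\|_{L^2L^2}\lesssim\|w\|_{X_\lambda}.
\end{equation}
\end{corollary}

\begin{proof}
By \eqref{eq:YBound}, $\mu^{5/2-\delta}\|u_\mu\|_{Y_\mu}\lesssim\mu^{\eps-\delta}$, which is summable. The first claim follows from \eqref{eq:Str}. For \eqref{eq:Key} use \eqref{eq:BilX} if $\mu\le\lambda$ and \eqref{eq:BilY} if $\mu>\lambda$, noting that $\I$ is symmetric.
\end{proof}

Since $\partial_jp$ and $\partial_j|B|=b\cdot\partial_jB$ are components of $e_\parallel\partial_jU$, Theorem \ref{thm:Strichartz} follows from Lemma \ref{lem:Maximal} and Corollary \ref{cor:Omega}. \hfill$\Box$

\section{Energy estimates at a single frequency}\label{sec:Energy}

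We modify $P$ by a term of order zero, so that the pressure appears as an exact gradient. Let $\LL w=Pw+\iota(w^B\cdot\partial_jB)_j$. With $q=w^p+B\cdot w^B$, this is
\begin{equation}\label{eq:L}
\LL w=\begin{pmatrix}
D_tw^p+\rho c^2\dv w^v\\
D_tw^v+\rho^{-1}(\nabla q-B\cdot\nabla w^B)\\
D_tw^B+B\dv w^v-B\cdot\nabla w^v\\
D_tw^\eta
\end{pmatrix}.
\end{equation}
The source terms will contain gradients, which only have to be tested against magnetosonic quantities. For $\Phi\ge0$, with $\Phi^*$ taken at scale $\lambda$, let
\[
[\Phi]_\lambda=\|\Omega\,\Phi^*\|_{L^2L^2}+\lambda^{\delta-\frac32}\|\Phi\|_{L^2L^\infty}.
\]
We define $\|G\|_{Z_\lambda}$ as the infimum of all $\sigma$ for which $G=F+\iota\nabla\pi$ with
\begin{equation}\label{eq:Z}
\begin{gathered}
\|F\|_{L^2L^2}\le\sigma,\qquad \|\pi\|_{L^\infty L^2}\le\lambda^{-\frac34}\sigma,\\
\int_0^T\!\!\int(\lambda|\pi|+|\nabla\pi|)\,\Phi\,dx\,dt\le T^{\frac12}\sigma\,[\Phi]_\lambda\quad\text{for all }\Phi\ge0 .
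\end{gathered}
\end{equation}
This quantity is countably subadditive. The goal of this section is the following estimate.

\begin{proposition}\label{prop:Linear}
Let $w$ be a wave of frequency $\lambda\ge2$, and let
\[
\D=T^{\frac14}\big(\|w\|_{X_\lambda}+\|\LL w\|_{Z_\lambda}\big).
\]
Then
\begin{align}
\|w\|_{L^\infty L^2}&\le C_K\|w(0)\|_2+C\D,\label{eq:LinearEnergy}\\
\|w\|_{X_\lambda}&\lesssim\|w\|_{Y_\lambda}+\D.\label{eq:LinearTube}
\end{align}
\end{proposition}

For the proof we fix a decomposition $\LL w=F+\iota\nabla\pi$ with $\sigma\lesssim T^{-1/4}\D$, and we put
\[
\E=\|w\|_{L^\infty L^2}+\D,\qquad \Phi=\M_\parallel w+\lambda^{-1}(\dv w^v)^* .
\]
Then $\Phi^*=\Phi\lesssim w^*$. By \eqref{eq:DivNull} and \eqref{eq:Maximal}, $\Phi\lesssim\sum_{\beta\ne\alpha}\M_\beta w$ for each $\alpha\in\{+,-,0\}$. Hence \eqref{eq:Key} and \eqref{eq:Str} give $[\Phi]_\lambda\lesssim\|w\|_{X_\lambda}$. Define
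\[
\Theta=\Big(|F|+|\dv v|\,w^*+\Omega\Phi+\sum_{(\alpha,\beta)\in\I}\Omega_\alpha\M_\beta w\Big)w^*+(\lambda|\pi|+|\nabla\pi|)\Phi .
\]
By Corollary \ref{cor:Omega}, \eqref{eq:Z}, and $\|w^*\|_{L^2L^2}\lesssim T^{1/2}\|w\|_{L^\infty L^2}$, we have
\begin{equation}\label{eq:Theta}
\int_0^T\!\!\int\Theta\,dx\,dt\lesssim\D^2 .
\end{equation}
The computations below are justified by \eqref{eq:Basic}, since $w$ is Lipschitz in time with values in every $H^k$.

\subsection{Balance laws}
We use the following densities and fluxes. They correspond to entropy, energy, and a variant of the cross helicity:
\begin{align*}
h_0&=|w^\eta|^2,& J_0&=0,\\
h_1&=\frac{|w^p|^2}{\rho c^2}+\rho|w^v|^2+|w^B|^2,& J_1&=2\big(qw^v-(w^v\cdot w^B)B\big),\\
h_2&=w^v\cdot\tilde w,\quad \tilde w=w^B-\frac{w^p}{\rho c^2}B,& J_2&=\rho^{-1}\big(qw^B-\tfrac12h_1B\big).
\end{align*}

\begin{lemma}\label{lem:Balance}
Let $0\le t_1<t_2\le T$. Let $g$ be a real Lipschitz function of $(t,x)$ with $|g|\lesssim1$ and $(t_2-t_1)^{1/2}|\nabla g|\lesssim\lambda^{3/4}$. Then, for $i=0,1,2$,
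\[
\Big[\int gh_i\,dx\Big]_{t_1}^{t_2}=\int_{t_1}^{t_2}\!\!\int(h_iD_tg+J_i\cdot\nabla g)\,dx\,dt+O(\D^2).
\]
\end{lemma}

\begin{proof}
We have $D_th_0=2w^\eta F^\eta=O(\Theta)$. By \eqref{eq:MHD}, $D_t\rho$ and $D_t(\rho c^2)$ are $O(|\dv v|)$. Hence \eqref{eq:L} and $\dv B=0$ give
\[
D_th_1+\dv J_1=2w^v\cdot\nabla\pi+O(\Theta).
\]
For $h_2$ we use $\dv w^B=0$ and compute
\begin{align*}
D_t\tilde w&=B\cdot\nabla w^v+O(|\nabla U||w^p|+|F|),\\
w^B\cdot(\nabla q-B\cdot\nabla w^B)&=\dv\big(qw^B-\tfrac12|w^B|^2B\big),\\
B\cdot(\nabla q-B\cdot\nabla w^B)&=B\cdot\nabla w^p+O(|\nabla U||w|).
\end{align*}
It follows that
\begin{multline*}
D_th_2=\tfrac12\dv(|w^v|^2B)-\rho^{-1}\dv\big(qw^B-\tfrac12|w^B|^2B\big)+\frac{\dv(|w^p|^2B)}{2\rho^2c^2}\\
+\rho^{-1}\tilde w\cdot\nabla\pi+O\big((|\nabla U||w^p|+|F|)|w|\big).
\end{multline*}
The last term is $O(\Theta)$, since $|w^p|\lesssim\Phi$. Moving the coefficients inside the divergences costs $O((|\nabla p|+|\nabla\eta|)|(1-e_0)w|^2)$. This is also $O(\Theta)$, because $|\nabla p|\lesssim\Omega_\parallel$ and $|\nabla\eta|\lesssim\Omega_0$. Thus
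\[
D_th_2+\dv J_2=\rho^{-1}\tilde w\cdot\nabla\pi+O(\Theta)=\rho^{-1}w^B\cdot\nabla\pi+O(\Theta).
\]

Multiply the three identities by $g$ and integrate. The terms $h_i\dv v$ are $O(\Theta)$. Integration by parts gives
\[
\Big|\int gw^v\cdot\nabla\pi\Big|+\Big|\int g\rho^{-1}w^B\cdot\nabla\pi\Big|\lesssim\int\lambda|\pi|\Phi+\int(|\nabla g|+|\nabla U|)|\pi||w| .
\]
We have $\||\nabla U||w|\|_2\lesssim\lambda^\eps\|w\|_2$ by \eqref{eq:Basic} and Bernstein's inequality. So the time integral of the last term is $O(T^{1/2}\sigma\|w\|_{L^\infty L^2})$, by \eqref{eq:Z} and the hypothesis on $g$. Now \eqref{eq:Theta} finishes the proof.
\end{proof}

Taking $g=1$ and adding the cases $i=0$ and $i=1$ proves \eqref{eq:LinearEnergy}.

\subsection{Reduction to half-wave equations}
We turn to \eqref{eq:LinearTube}. Fix a scale $\mu\le\lambda$, a cell $I\times Q$, an index $\alpha\in\{+,-,0\}$, and a point $x_0$ with $|x_0-x_Q|\lesssim\ell$. Put
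\[
V=V_\alpha(U_Q),\qquad z=x-x_0-(t-t_I)V,\qquad R=\mu^{-1}L^{\frac13}=\ell L^{-\frac23}.
\]
Let $0\le\chi\le1$ be smooth, equal to $1$ on the unit ball, and supported in the ball of radius $2$. We first estimate the magnetosonic part in a tube of the larger width $R$.

\begin{lemma}\label{lem:Magnetosonic}
We have
\[
\int_I\int_{|z|\le4R}|e_\parallel(U_Q)w|^2\,dx\,dt\lesssim\ell L^{-\frac13}\E^2 .
\]
\end{lemma}

\begin{proof}
Fix $j\in\{1,\dots,4\}$, and let
\[
f=\Op(\psi m_j)w,\qquad f_Q=m_j(U_Q,D)w,\qquad \mathsf H=\lambda\Op(\psi\omega_j).
\]
By \eqref{eq:Diagonal}, the sum over $j$ of the functions $f_Q$ is $\mathcal C(U_Q,D)w$. Its first three components determine $e_\parallel(U_Q)w$. So it suffices to prove the estimate for $f_Q$.

\emph{The half-wave equation.} We have $\LL w=\partial_tw+i\lambda\Op(\psi A)w+O(\Omega)w$. By \eqref{eq:Diagonal} and Lemma \ref{lem:Calculus},
\begin{equation}\label{eq:HalfWave}
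\partial_tf+i\mathsf Hf=\Op(\psi m_j)\LL w+\mathsf Rw
\end{equation}
with a remainder $\mathsf R$. Next, $\PP\hat w=\hat w$, and $\mathcal C(U,\xi)\hat w$ is a linear function of $e_\parallel(U)\hat w$ and $\xi\cdot\hat w^v/|\xi|$ with smooth coefficients. Hence \eqref{eq:Maximal} gives $f^*\lesssim\Phi$. Consequently, a remainder applied to $w$ or $f$ and paired with $f$ is $O(\int\Theta\,dx)$.

\emph{The multiplier.} Let
\[
\theta(\xi)=\psi(\xi/\lambda)\big(\omega_j(U_Q,\xi)-V\cdot\xi\big),\qquad \theta_k=\partial_{\xi_k}\theta .
\]
For fixed $k\in\{1,2,3\}$ we use the bounded self-adjoint operator
\[
\mathsf B=\tfrac12\big(g\,\theta_k(D)+\theta_k(D)\,g\big),\qquad g=\arctan(z_k/R)\,\chi(z/(8\ell)).
\]
By Lemma \ref{lem:Calculus}, $\mathsf H^\dagger-\mathsf H$ and $[\mathsf H,\theta_k(D)]$ are remainders. Moreover,
\[
|\la\Op(\psi m_j)\LL w,\mathsf Bf\ra|\lesssim\int(|F|+|\nabla\pi|)\Phi\,dx\lesssim\int\Theta\,dx.
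\]
With $\mathsf C=\partial_tg+i[\mathsf H,g]$, equation \eqref{eq:HalfWave} therefore yields
\begin{equation}\label{eq:Multiplier}
\frac d{dt}\la\mathsf Bf,f\ra=\tfrac12\big\la(\mathsf C\theta_k(D)+\theta_k(D)\mathsf C)f,f\big\ra+O\Big(\int\Theta\,dx\Big).
\end{equation}

\emph{Freezing the main term.} For $t\in I$, the function $g$ is supported within distance $O(\ell)$ of $x_Q$, and $|\partial_{t,x}g|\lesssim R^{-1}$. So the kernel of $[\mathsf H,g]$ is $O(R^{-1}\lambda^3\la\lambda(x-y)\ra^{-10})$, and it vanishes unless $x$ or $y$ is within distance $O(\ell)$ of $x_Q$. Recall that $\lambda\ell\ge1$. By \eqref{eq:Freeze} and Schur's test, we may replace $U$ by $U_Q$ in $\mathsf C$ and in $f$ in the main term of \eqref{eq:Multiplier}. The error is $O(R^{-1}L^{-1}\|w\|_2^2)$.

In Fourier variables, the resulting quadratic form in $f_Q$ has the kernel
\[
\tfrac i2\,\hat g(\xi-\xi')\,\big(\theta(\xi)-\theta(\xi')\big)\big(\theta_k(\xi)+\theta_k(\xi')\big).
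\]
Here we used $\partial_tg=-V\cdot\nabla g$, and that $\psi(\cdot/\lambda)=1$ on the Fourier support of $f_Q$. Consider
\begin{multline*}
\big(\theta(\xi)-\theta(\xi')\big)\big(\theta_k(\xi)+\theta_k(\xi')\big)\\
-\sum_l(\xi_l-\xi'_l)\big(\theta_k(\xi)\theta_l(\xi')+\theta_l(\xi)\theta_k(\xi')\big).
\end{multline*}
This function is $O(|\xi-\xi'|^2)$, and it is odd in $\xi-\xi'$ for fixed $\xi+\xi'$. Hence it vanishes to third order on the diagonal. For $|\xi|,|\xi'|\le2\lambda$ it is thus a sum of cubic monomials in $\xi-\xi'$, each multiplied by $\lambda^{-2}$ and a $C_c^\infty$-function of $(\xi/\lambda,\xi'/\lambda)$. Separating variables by Fourier inversion, we bound its contribution by $\lambda^{-2}\|\nabla^3g\|_\infty\|w\|_2^2\lesssim\lambda^{-2}R^{-3}\|w\|_2^2$.

Both $R^{-1}L^{-1}$ and $\lambda^{-2}R^{-3}$ are at most $\ell^{-1}$. Up to $O(\ell^{-1}\|w\|_2^2)$, the main term of \eqref{eq:Multiplier} is therefore
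\[
\sum_l\operatorname{Re}\la\partial_lg\;\theta_l(D)f_Q,\theta_k(D)f_Q\ra
=\frac1R\int\frac{\chi(z/(8\ell))}{1+z_k^2/R^2}|\theta_k(D)f_Q|^2dx+O(\ell^{-1}\|w\|_2^2).
\]
Integrating \eqref{eq:Multiplier} over $I$ and using \eqref{eq:Theta}, we obtain
\begin{equation}\label{eq:Smoothing}
\int_I\int_{|z|\le8R}|\theta_k(D)f_Q|^2\,dx\,dt\lesssim R\,\E^2\qquad(k=1,2,3).
\end{equation}

\emph{Removing the weight $\theta_k$.} By Lemma \ref{lem:Diagonalization}(ii), $f_Q=\sum_k\theta_k(D)f_k$ with $f_k=m_{jk}(U_Q,D)w$, and $\|f_k\|_2\lesssim\|w\|_2$. Let $\zeta=\chi(z/(4R))$. The commutator $[\theta_k(D),\zeta]$ has norm $O((\lambda R)^{-1})$ on $L^2$. By \eqref{eq:Smoothing},
\begin{align*}
\int_I\int\zeta|f_Q|^2\,dx\,dt&=\sum_k\int_I\big\la f_k,\ \zeta\theta_k(D)f_Q+[\theta_k(D),\zeta]f_Q\big\ra\,dt\\
&\lesssim\big((\ell R)^{\frac12}+\ell(\lambda R)^{-1}\big)\E^2\lesssim\ell L^{-\frac13}\E^2.\qedhere
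\end{align*}
\end{proof}

\subsection{Proof of Proposition \ref{prop:Linear}}
We keep the above notation and claim that, for every $\beta\ne\alpha$,
\begin{equation}\label{eq:ThinTube}
\int_I\int_{|z|\le2/\mu}|e_\beta(U_Q)w|^2\,dx\,dt\lesssim\ell L^{-\frac13}\E^2 .
\end{equation}
For the index $\parallel$ this is contained in Lemma \ref{lem:Magnetosonic}. Let $\beta\in\{+,-,0\}$, and let $\rho_Q$ and $b_Q$ be the values of $\rho$ and $b$ at $U_Q$. Besides $(h_0,J_0)$ we use
\[
h_\pm=h_1\mp2\sqrt{\rho_Q}\,h_2,\qquad J_\pm=J_1\mp2\sqrt{\rho_Q}\,J_2 .
\]
Suppose for a moment that all coefficients are evaluated at $U_Q$. Modulo $O(|e_\parallel w|^2)$ we then have $b\cdot J_1=-2|B|h_2$ and $b\cdot J_2=-|B|h_1/(2\rho)$. Modulo the same error, it follows that
\[
h_\pm=|\sqrt\rho\,w^v_\perp\mp w^B_\perp|^2,\qquad b\cdot J_\pm=\pm a\,h_\pm .
\]
Denote the square on the right of the first identity by $\bar h_\pm$, and let $\bar h_0=h_0$. Then $\bar h_\beta\sim|e_\beta(U_Q)w|^2$.

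We apply Lemma \ref{lem:Balance} on $I$ to $(h_\beta,J_\beta)$ with
\[
g=\arctan(\mu\,b_Q\cdot z)\,\chi(z/(2R)).
\]
This is allowed because $\ell^{1/2}\mu\le\lambda^{3/4}$. By \eqref{eq:Freeze},
\begin{multline*}
h_\beta D_tg+J_\beta\cdot\nabla g=O(R^{-1}|w|^2)\\
+\frac{\mu\,\chi(z/(2R))}{1+(\mu\,b_Q\cdot z)^2}\Big(b_Q\cdot(V_\beta-V_\alpha)(U_Q)\,\bar h_\beta+O\big(|e_\parallel(U_Q)w|^2+L^{-1}|w|^2\big)\Big).
\end{multline*}
The coefficient of $\bar h_\beta$ in the bracket is a constant of modulus $\gtrsim1$. We divide by $\mu$ and use Lemma \ref{lem:Magnetosonic}. This bounds the left-hand side of \eqref{eq:ThinTube} by a multiple of
\[
\big(\mu^{-1}+\ell(\mu R)^{-1}+\ell L^{-\frac13}+\ell L^{-1}\big)\E^2\lesssim\ell L^{-\frac13}\E^2,
\]
as claimed.

It remains to pass to maximal functions. Let $\T\subset I\times Q$ be an $\alpha$-tube. We have $\lambda^{\eps-1}\le L^{-1}$, and $|U(t,y)-U_Q|\lesssim L^{-1}\la\lambda(x-y)\ra$ for $(t,x)\in I\times Q$. Thus \eqref{eq:Peetre} gives on $I\times Q$
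\[
\M_\beta w(t,x)^2\lesssim\int\lambda^3\la\lambda h\ra^{-6}\big(|e_\beta(U_Q)w|^2+L^{-2}|w|^2\big)(t,x+h)\,dh .
\]
For $|h|\le\ell$, the translate of $\T$ by $h$ lies in $\{|z|\le2/\mu\}$ for an admissible choice of $x_0$, so \eqref{eq:ThinTube} applies. The integral of the weight over $|h|>\ell$ is $O(L^{-3})$. Hence
\[
\|\M_\beta w\|_{L^2(\T)}^2\lesssim\ell L^{-\frac13}\E^2=\ell\mu^{-2\delta}\E^2 .
\]
This proves \eqref{eq:LinearTube}. \hfill$\Box$

\section{Improved local well-posedness}\label{sec:LWP}

We follow the usual scheme of a priori bounds, estimates for differences, and approximation by smooth solutions (cf. \cite{IfrimTataru}).

\subsection{Estimates for the source terms}
Let $\F(U)=A^j(U)\partial_jU$. Its linearization and the quadratic term which we keep are
\begin{align*}
\F'(U)f&=A^j(U)\partial_jf+dA^j(U)[f]\,\partial_jU,\\
N(f,g)&=dA^j(U)[f]\,\partial_jg+dA^j(U)[g]\,\partial_jf .
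\end{align*}
Taylor's formula for $A^j$ gives
\begin{equation}\label{eq:Taylor}
\F(U+f)=\F(U)+\F'(U)f+\tfrac12N(f,f)+O\big(|f|^2|\nabla(U+f)|\big).
\end{equation}
In this subsection $\lambda\ge2$.

\begin{lemma}\label{lem:Quadratic}
For waves $f$ and $g$ of frequencies $\mu\le\nu$,
\[
\|S_\lambda N(f,g)\|_{Z_\lambda}\lesssim\max(\lambda,\nu)^{-\delta}\nu^{\frac52}\|f\|_{Y_\mu}\|g\|_{Y_\nu}.
\]
\end{lemma}

\begin{proof}
Normalize both norms to one. If $\lambda\ge32\nu$, we may replace $dA^j(U)$ by $(1-S_{\le\lambda/8})dA^j(U)=O(\lambda^{\eps-1})$. Bernstein's inequality then gives the bound $\lambda^{\eps-1}\nu^{5/2}$ in $L^\infty L^2$.

Let $\lambda<32\nu$ and $\pi=S_\lambda(f^B\cdot g^B)$. By \eqref{eq:NullSplit},
\[
S_\lambda N(f,g)=S_\lambda\big(n_U(f,\nabla g)+n_U(g,\nabla f)\big)+[S_\lambda,\iota]\nabla(f^B\cdot g^B)+\iota\nabla\pi .
\]
The first term is $O(\nu^{5/2-\delta})$ in $L^2L^2$ by \eqref{eq:Null}, \eqref{eq:Maximal}, and \eqref{eq:BilY}. The second is $O(\lambda^\eps\nu^{3/2})$ by \eqref{eq:Commutator}. Since $\|f^B\cdot g^B\|_1\le1$, we have $\|\pi\|_2\lesssim\lambda^{3/2}$ and $\lambda\|\pi\|_1+\|\nabla\pi\|_1\lesssim\lambda$. Moreover, $\|\Phi\|_{L^1L^\infty}\le T^{1/2}\lambda^{3/2-\delta}[\Phi]_\lambda$ for every $\Phi\geq 0$. Hence the conditions on $\pi$ in \eqref{eq:Z} hold with $\sigma\lesssim\lambda^{5/2-\delta}$.
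\end{proof}

Next we compare $\LL$ with the linearized operator. Put
\[
\mathcal K_\lambda f=\LL S_\lambda f-S_\lambda\big(\partial_tf+\F'(U)f\big).
\]
The time derivatives cancel, and $\mathcal K_\lambda$ is bounded on $L^2(\R^3)$ by \eqref{eq:Basic} and \eqref{eq:Commutator}.

\begin{lemma}\label{lem:Commutator}
For a wave $f$ of frequency $\nu$,
\[
\|\mathcal K_\lambda f\|_{Z_\lambda}\lesssim
\begin{cases}
\|f\|_{X_\nu},&\lambda/8\le\nu\le8\lambda,\\
\max(\lambda,\nu)^{\eps-\delta}\|f\|_{Y_\nu},&\text{otherwise}.
\end{cases}
\]
\end{lemma}

\begin{proof}
\emph{Comparable frequencies.} Let $k$ be the kernel of $S_\lambda$. Then
\begin{multline*}
-\mathcal K_\lambda f(x)=\int k(x-y)\big(A^j(U(y))-A^j(U(x))\big)\partial_jf(y)\,dy\\
+S_\lambda\big(dA^j(U)[f]\,\partial_jU\big)-\iota\,(S_\lambda f^B\cdot\partial_jB)_j .
\end{multline*}
In the integral we replace the difference by $dA^j(U(x))[U(y)-U(x)]$. We then apply \eqref{eq:NullSplit} to the first two terms and commute $\iota$ with $S_\lambda$ in the second. By H\"older continuity and $\||\nabla U||f|\|_2\lesssim\lambda^\eps\|f\|_2$, the errors are $O(\lambda^{2\eps-1}\|f\|_2)$ in $L^2$. The three terms with the factor $\iota$ add up to $\iota\nabla\pi$, where
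\[
\pi(x)=S_\lambda(B\cdot f^B)-B\cdot S_\lambda f^B=\int k(x-y)(B(y)-B(x))\cdot f^B(y)\,dy .
\]
The other terms are
\begin{equation}\label{eq:NullTerms}
\int k(x-y)\,n_{U(x)}\big(U(y)-U(x),\nabla f(y)\big)\,dy+S_\lambda n_U(f,\nabla U).
\end{equation}
Let $\Xi=\sum_{(\alpha,\beta)\in\I}\Omega_\alpha\M_\beta f$. By Lemmas \ref{lem:Null} and \ref{lem:Maximal}, $|n_U(f,\nabla U)|\lesssim\Xi$ and
\[
\big|n_{U(x)}\big(U(y)-U(x),\nabla f(y)\big)\big|\lesssim\la\lambda(x-y)\ra^6\big(\Xi(x)+\Xi(y)\big).
\]
So \eqref{eq:NullTerms} is $O(\|f\|_{X_\nu})$ in $L^2L^2$, by \eqref{eq:Key}.

Finally, $\|\pi\|_2\lesssim\lambda^{\eps-1}\|f\|_2$. Differentiating the integral for $\pi$ in $x$ and using Lemma \ref{lem:Maximal}, we find
\[
(\lambda|\pi|+|\nabla\pi|)(x)\lesssim\int\lambda^3\la\lambda(x-y)\ra^{-10}(\Omega(x)+\Omega(y))|f(y)|\,dy .
\]
Hence $\int(\lambda|\pi|+|\nabla\pi|)\Phi\,dx\lesssim\|\Omega\Phi^*\|_2\|f\|_2$ for every $\Phi\ge0$. This gives the conditions on $\pi$ in \eqref{eq:Z}.

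\emph{Separated frequencies.} Now $\mathcal K_\lambda f=-S_\lambda\F'(U)f$. Let $\kappa=\max(\lambda,\nu)\geq 16$, $W=\bar U+S_{\le\kappa/16}u$, and $u^\sharp=U-W$. Then
\[
\F'(U)f=\F'(W)f+N(u^\sharp,f)+O\big(|u^\sharp|^2|\nabla f|+|u^\sharp||f||\nabla W|\big).
\]
The last term is $O(\kappa^{2\eps-1}\|f\|_2)$ in $L^2$ by \eqref{eq:Basic}. By the frequency separation, $S_\lambda\F'(W)f$ does not change if we apply $1-S_{\le\kappa/8}$ to the coefficients $A^j(W)$ and $dA^j(W)[\,\cdot\,]\partial_jW$. This operator annihilates constants, $W$, and $\nabla W$. We expand $A^j$ and $dA^j$ around $W(x)$ in its kernel representation and use $|\nabla W|\lesssim\kappa^\eps$. The new coefficients are then seen to be $O(\kappa^{2\eps-2})$ and $O(\kappa^{2\eps-1})$, respectively. So $\|S_\lambda\F'(W)f\|_2\lesssim\kappa^{2\eps-1}\|f\|_2$. Lastly, Lemma \ref{lem:Quadratic} and \eqref{eq:YBound} give
\[
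\|S_\lambda N(u^\sharp,f)\|_{Z_\lambda}\lesssim\sum_{\mu\ge\kappa/8}\mu^{\eps-\delta}\|f\|_{Y_\nu}\lesssim\kappa^{\eps-\delta}\|f\|_{Y_\nu}.\qedhere
\]
\end{proof}

\subsection{A priori estimates}
We call $(\vartheta_\lambda)$ a \emph{weight} if $\vartheta_1=1$ and $2^2\le\vartheta_{2\lambda}/\vartheta_\lambda\le2^{14/5}$. We write $\|f\|_{H^\vartheta}^2=\sum_\lambda\vartheta_\lambda^2\|f_\lambda\|_2^2$. These norms include those of $H^s$ for $2\le s\le\frac{14}5$.

\begin{proposition}\label{prop:APriori}
There is $T_0=T_0(K,M)>0$ such that, if \eqref{eq:Standing} holds with $T\le T_0$, then for every weight
\[
\sup_{t\in[0,T]}\|u(t)\|_{H^\vartheta}\le C_K\big(1+\|u(0)\|_{H^\vartheta}\big).
\]
\end{proposition}

\begin{proof}
Let $x_\lambda=\|u_\lambda\|_{X_\lambda}$ and $(\mathcal Sx)_\lambda=\sum_{\nu\ge\lambda/16}x_\nu$. For $\lambda\ge2$ put $W=\bar U+S_{\le\lambda/32}u$ and $u^\sharp=U-W$. Then $S_\lambda u^\sharp=u_\lambda$. The equation and \eqref{eq:Taylor} with $f=-u^\sharp$ give
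\[
\LL u_\lambda=\mathcal K_\lambda u^\sharp+\tfrac12S_\lambda N(u^\sharp,u^\sharp)-S_\lambda\F(W)+S_\lambda O(|u^\sharp|^2|\nabla W|).
\]
The last term is $O(\lambda^{2\eps-1-s_0})$ in $L^2$. In the kernel representation of $S_\lambda\F(W)(x)$, expand $A^j$ to third order around $W(x)$. The polynomial part has frequencies at most $\lambda/4$ and is annihilated. The remainder is $O(\lambda^{4\eps-4})$ in $L^2$. Both bounds are $O(\lambda^{-3})$.

By Lemma \ref{lem:Commutator}, $\|\mathcal K_\lambda u^\sharp\|_{Z_\lambda}\lesssim(\mathcal Sx)_\lambda$. By Lemma \ref{lem:Quadratic} and \eqref{eq:YBound},
\[
\|S_\lambda N(u^\sharp,u^\sharp)\|_{Z_\lambda}\lesssim\sum_{\lambda/16\le\mu\le\nu}\nu^{\eps-\delta}x_\mu\lesssim(\mathcal Sx)_\lambda .
\]
Proposition \ref{prop:Linear} and \eqref{eq:YBound} now yield
\begin{align}
\|u_\lambda\|_{L^\infty L^2}&\le C_K\|u_\lambda(0)\|_2+CT^{\frac14}\big(\lambda^{-3}+(\mathcal Sx)_\lambda\big),\label{eq:SeqEnergy}\\
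x_\lambda&\le C\big(\|u_\lambda(0)\|_2+\lambda^{2\eps-3}\big)+CT^{\frac14}(\mathcal Sx)_\lambda .\label{eq:SeqX}
\end{align}
Both inequalities also hold for $\lambda=1$, since $\|\partial_tu_1\|_2+x_1\lesssim1$.

The operator $\mathcal S$ is positive, and it is bounded on the weighted spaces $\ell^2_\vartheta$ uniformly in $\vartheta$. Choose $T_0$ so that $CT^{1/4}\mathcal S$ has norm at most $\frac12$ on all of them. By \eqref{eq:Trivial} we have $x_\lambda\lesssim\lambda^{\delta-s_0}$, so $x\in\ell^2_\vartheta$ for the particular weight $\vartheta_\lambda=\lambda^2$. We may therefore iterate \eqref{eq:SeqX} and bound $x$ by the Neumann series. Since $3-2\eps>\frac{14}5$, this gives
\[
\|x\|_{\ell^2_\vartheta}\lesssim1+\|u(0)\|_{H^\vartheta}
\]
for every weight. Insert this into \eqref{eq:SeqEnergy} and decrease $T_0$.
\end{proof}

\subsection{Differences of solutions}

\begin{proposition}\label{prop:Difference}
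There is $T_0=T_0(K,M)>0$ such that any two solutions $U$ and $U'$ which satisfy \eqref{eq:Standing} with $T\le T_0$ obey
\[
\|U'-U\|_{L^\infty L^2}\lesssim\|U'(0)-U(0)\|_2 .
\]
\end{proposition}

\begin{proof}
Let $w=U'-U$, $\Lambda=\|w\|_{L^\infty L^2}$, $x_\lambda=\|w_\lambda\|_{X_\lambda}$, and $y_\lambda=\|w_\lambda\|_{L^\infty L^2}$. All spaces and operators refer to $U$. We have $Pw=(A^j(U)-A^j(U'))\partial_jU'$, so \eqref{eq:Commutator} gives
\begin{equation}\label{eq:DiffY}
\|w_\lambda\|_{Y_\lambda}\le y_\lambda+C\lambda^{\eps-\frac12}\Lambda\lesssim\Lambda .
\end{equation}
Since $y_\lambda\lesssim\lambda^{-s_0}$, it follows from \eqref{eq:Trivial} that $x\in\ell^2$. By \eqref{eq:Taylor},
\[
\LL w_\lambda=\mathcal K_\lambda w-\tfrac12S_\lambda N(w,w)+S_\lambda G,\qquad |G|\lesssim|w|^2|\nabla U'| .
\]
We claim that
\begin{equation}\label{eq:DiffSource}
\Big(\sum_{\lambda\ge2}\|\LL w_\lambda\|_{Z_\lambda}^2\Big)^{\frac12}\lesssim\|x\|_{\ell^2}+\Lambda .
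\end{equation}
For the first term, Lemma \ref{lem:Commutator} and \eqref{eq:DiffY} give
\[
\|\mathcal K_\lambda w\|_{Z_\lambda}\lesssim\sum_{\lambda/8\le\nu\le8\lambda}x_\nu+\lambda^{\eps-\delta}\log(2\lambda)\,\Lambda .
\]
For the third term we use almost orthogonality in $L^2L^2$ and
\[
\|G\|_2\lesssim\|w\|_6^2\|\nabla U'\|_6\lesssim\|w\|_2\|w\|_{H^2}\lesssim\Lambda .
\]

We expand $N(w,w)$ into the terms $N(w_\mu,w_\nu)$ with $\mu\le\nu$, and we put $\Lambda_\infty=\|w\|_{L^\infty L^\infty}$. Suppose first that $\nu^{1/2}\Lambda_\infty\le1$. The coefficients of $P$ differ from those of the corresponding operator for $U'$ by $O(\nu^{-1/2})$. So \eqref{eq:YBound}, applied to both solutions, gives $\|w_\nu\|_{Y_\nu}\lesssim\nu^{-s_0}$. By Lemma \ref{lem:Quadratic} and \eqref{eq:DiffY}, these terms contribute to the $Z_\lambda$-norm at most a multiple of
\[
\sum_\nu\max(\lambda,\nu)^{-\delta}\nu^\eps\log(2\nu)\,\Lambda\lesssim\lambda^{\eps-\delta}\log(2\lambda)\,\Lambda .
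\]
Suppose next that $\nu^{1/2}\Lambda_\infty>1$. By interpolation, $\|w\|_\infty^3\lesssim\|w\|_2\|w\|_{H^{9/4}}^2\lesssim\Lambda$. Hence
\[
\|N(w_\mu,w_\nu)\|_2\lesssim\Lambda_\infty\nu^{1-s_0}\le\Lambda_\infty^3\nu^{2-s_0}\lesssim\nu^{2-s_0}\Lambda .
\]
The sum of these terms is $O(\Lambda)$ in $L^2$, and it is treated like $G$. This proves \eqref{eq:DiffSource}.

For $\lambda=1$ we have $y_1\le\|w_1(0)\|_2+CT\Lambda$ and $x_1\lesssim\Lambda$. Note also that $\Lambda\lesssim\|y\|_{\ell^2}\le\|x\|_{\ell^2}$. Proposition \ref{prop:Linear}, \eqref{eq:DiffY}, and \eqref{eq:DiffSource} therefore give
\[
\|y\|_{\ell^2}\lesssim\|w(0)\|_2+T^{\frac14}\|x\|_{\ell^2},\qquad
\|x\|_{\ell^2}\lesssim\|y\|_{\ell^2}+T^{\frac14}\|x\|_{\ell^2}.
\]
For small $T$ we conclude that $\Lambda\lesssim\|x\|_{\ell^2}\lesssim\|w(0)\|_2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:LWP}}\label{subsec:Conclusion}
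We use the classical theory in the following form (\cite{Kato,Majda}, \cite[Chapter 5]{Taylor}). Let $s'>\frac52$. Data in $\bar U+H^{s'}$ with values in a compact subset of $\OO$ have a unique local solution in $\bar U+C_tH^{s'}$. It can be continued as long as it stays in a compact subset of $\OO$ and $\nabla U$ stays bounded. For smooth solutions the constraint is preserved, because $\partial_t\dv B+\dv(v\dv B)=0$.

\emph{Uniform bounds.} Let $K\subset\OO$ be a compact neighbourhood of $K_0$, and let $U^n$ be the smooth solution with data $\bar U+S_{\le2^n}(U_0-\bar U)$. These data converge to $U_0$ uniformly and in $H^s$. Choose $M=M(K,M_0)$ so large that, for these data, the conclusion of Proposition \ref{prop:APriori} with $\vartheta_\lambda=\lambda^{s_0}$ bounds the $H^{s_0}$-norm by $M/2$.

As long as $U^n$ satisfies \eqref{eq:Standing} and $t\le T_0(K,M)$, we have
\[
\|U^n(t)-\bar U\|_{H^{s_0}}\le M/2,\qquad \|U^n(t)-U^n(0)\|_\infty\le C(K,M)\,t^{1-\eps}.
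\]
Moreover, Proposition \ref{prop:APriori} bounds $U^n-\bar U$ in $H^{14/5}$, and hence $\nabla U^n$ in $L^\infty$, by a constant depending on $n$. A continuity argument gives $T=T(K_0,M_0)\in(0,T_0]$ such that, for all large $n$, the solution $U^n$ exists on $[0,T]$ and satisfies \eqref{eq:Standing}.

\emph{Existence and continuous dependence.} We control the high frequencies by a slightly stronger weight, a device used for example in \cite{KochTzvetkov}. A convergent sequence in $H^s$, $s_0\le s\le\frac52$, has uniformly small high-frequency tails. It is therefore bounded in $H^\vartheta$ for some weight with $\vartheta_\lambda\lambda^{-s}\to\infty$. By Proposition \ref{prop:APriori}, the corresponding solutions have uniformly small tails in $C([0,T];H^s)$. By Proposition \ref{prop:Difference}, they form a Cauchy sequence in $\bar U+C([0,T];L^2)$. Hence they converge in $\bar U+C([0,T];H^s)$.

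Applied to $U^n$, this produces a solution $U$ which satisfies \eqref{eq:Standing}, and (i) follows. Applied to the solutions for an arbitrary convergent sequence of data, it gives the continuity in (iii). The Lipschitz bound in (iii) is Proposition \ref{prop:Difference}.

\emph{Uniqueness and higher regularity.} Two solutions as in (ii) satisfy \eqref{eq:Standing} with some common $K$ and $M$. So (ii) follows by applying Proposition \ref{prop:Difference} on finitely many short intervals. For (iv), the classical solution agrees with $U$ on its interval of existence. Proposition \ref{prop:APriori} bounds $U-\bar U$ in $H^{\min(s',14/5)}$ on $[0,T]$. Hence $\nabla U$ is bounded, and the continuation criterion applies. \hfill$\Box$

\end{document}
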